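\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\oo}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\hook}{\hookrightarrow}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fl}{\operatorname{Fl}}

\title{A Dold--Thom theorem for Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

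\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a connected quasi-projective complex scheme whose irreducible
components have dimension at least two. We regard the Hilbert scheme
$\Hilb^d(X)$ of $d$ points as a configuration space with summable labels, and
prove that $\pi_i\Hilb^d(X)$ is the connective K-homology group $ku_i(X)$ when
$i>0$ and $d$ is large. No condition is imposed on the singularities of $X$.
If $X$ is smooth of dimension $n$, there is a $d$-connected map from
$\Hilb^d(X)$ to a component of the space of compactly supported maps
$X\to BU\langle 2n\rangle$, and this range is optimal. The same results hold
for Quot schemes of vector bundles.
\end{abstract}

\section*{Introduction}

The oldest configuration space with summable labels is the symmetric product.
Dold and Thom \cite{DT} proved that the homotopy groups of $\Sym^d X$ tend to
the homology groups of a connected complex $X$. Segal obtained connective
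K-homology by using orthogonal vector spaces as labels \cite{Segal77}, and he
used divisors to compare spaces of rational functions with double loop spaces
\cite{Segal79}. Salvatore \cite{Salvatore} allowed labels whose sum is only
as commutative as the ambient dimension requires. He identified the resulting
configuration spaces on a closed manifold with section spaces, provided that
the labels have homotopy inverses. This is now called nonabelian Poincar\'e
duality \cite[5.5.6]{Lurie}. His paper ends with an invitation to look for
further approximation theorems of this kind.

Algebraic geometry has a configuration space of its own, the Hilbert scheme
$\Hilb^d(X)$ of subschemes of length $d$. Its particles are labelled by
ideals of finite colength, and the label produced by a collision depends on how
the particles approach each other. The general theory does not determine its
topology. The labels have no inverses, and the homotopy type of the space of
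labels is itself unknown.

For a smooth curve $\Hilb^d(X)$ is the symmetric product. For a smooth surface
it is a manifold \cite{Fogarty}, whose Betti numbers were found by Ellingsrud and
Str{\o}mme \cite{ES} and by G\"ottsche \cite{Gottsche}. Starting from dimension
three it is singular and reducible for large $d$ \cite{Iarrobino}, and in high
dimension it has, up to retraction, every type of singularity defined over
$\Z$ \cite{Jelisiejew}. Hartshorne \cite{Hartshorne} and Fogarty
\cite{Fogarty} proved connectedness theorems, and Horrocks \cite{Horrocks}
treated the fundamental group. Hoyois, Jelisiejew, Nardin, Totaro and Yakerson
\cite{HJNTY} showed that $\Hilb^d(\C^n)$ agrees with $BU(d-1)$ up to a degree
close to $2(n-d)$; see also \cite{Totaro}. That range is empty when $X$ is fixed
and $d$ is large. As far as we know, even the stabilization of the Betti
numbers of $\Hilb^d(\C^3)$ has not been proved before.

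We determine the limiting homotopy type in every dimension $n\geq2$, for singular
as well as smooth $X$, and we find the optimal stable range in the smooth case.
The argument compares the Quot scheme $Q^d(E)$ of length $d$ quotients of a vector
bundle $E$ with $Q^d(E\oplus\oo^N)$. The Hilbert scheme is the case $E=\oo$.
The paper is arranged as follows.

The first section collects estimates for cohomology with compact supports. As in
\cite{Segal79}, these allow us to work one stratum at a time. In the second
section we show that $Q^d(E\oplus\oo^N)$ tends to Segal's configuration space
as $N$ grows. This defines a map
$$\alpha_d:Q^d(E)\longrightarrow\Omega^\infty_d(ku\wedge X_+)$$
to the component of degree $d$ of the infinite loop space. In the third section we
study quotients supported at one point, which may be singular. We prove that
in low degrees their cohomology becomes independent of $N$ as the length grows.
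In the fourth section we make this precise at a smooth point, by letting the
particles move on a line. In the fifth section we pass from a point to all
of $X$, and obtain the main results.

\medskip

\noindent{\bf Theorem 5.2.} {\em Let $X$ be a connected quasi-projective complex
scheme whose irreducible components have dimension at least two, and let $E$ be
a vector bundle of positive rank. Then the connectivity of $\alpha_d$ tends to
infinity with $d$. In particular $\pi_i\Hilb^d(X)\cong ku_i(X)$ for $i>0$ and
$d$ large.}

\medskip

\noindent{\bf Theorem 5.3.} {\em If moreover $X$ is smooth, then $\alpha_d$ is
$d$-connected. In particular $\pi_i\Hilb^d(X)\cong ku_i(X)$ for $0<i<d$.}

\medskip

In this range the Hilbert scheme sees only the stable homotopy type of $X$. It
is insensitive to the dimension, the singularities and the nilpotent structure.
The bound in Theorem 5.3 cannot be improved for any $d$ in any dimension.
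Poincar\'e duality turns the theorem into an approximation of a mapping space.

\medskip

\noindent{\bf Corollary 5.5.} {\em If $X$ is smooth and connected of dimension
$n\geq2$, then there is a $d$-connected map from $\Hilb^d(X)$ to a component of
$\Map_c(X,BU\langle2n\rangle)$.}

\medskip

We also extend the stable form of G\"ottsche's formula to all dimensions, and
compute the integral cohomology in the case of affine space.

\medskip

\noindent{\bf Corollary 5.6.} {\em For every $n\geq2$, the ring
$H^*(\Hilb^d(\C^n);\Z)$ agrees in degrees less than $d$ with the polynomial ring
on the Chern classes of the tautological bundle.}

\section{Compact supports}

Schemes are of finite type over $\C$. Topological statements about a scheme
refer to its complex points with the classical topology. A map of connected
spaces is {\em $q$-connected} if it is bijective on $\pi_i$ for $i<q$ and
surjective on $\pi_q$. A {\em stratification} is a finite partition whose pieces can be
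ordered so that every initial union is closed. Cohomology means sheaf cohomology.

\begin{defi}
Fix a field $\Bbbk$. For a locally compact Hausdorff space $Y$ we let $v(Y)$ be the
least $i$ such that $H^i_c(Y;\Bbbk)\neq0$, and $v(Y)=\infty$ if there is none.
\end{defi}

All our bounds on $v$ will be independent of $\Bbbk$. If $Y$ is semialgebraic and
$v(Y)\geq q$ for every field, then $R\Gamma_c(Y;\Z)$ is equivalent to a finite
complex of finitely generated free groups in degrees $\geq q$. The bound then holds
with any constant coefficients.

\begin{lem}\label{basic}
\begin{enumerate}
\item If every stratum of $Y$ has $v\geq q$, then $v(Y)\geq q$.
\item If every fiber of a map $Y\to B$ of locally compact Hausdorff spaces has
$v\geq q$, then $v(Y)\geq q$.
\item We have $v(Y\times Y')=v(Y)+v(Y')$.
\item If $Y\to B$ is a holomorphic submersion with contractible fibers of complex
dimension $e$, then $v(Y)=v(B)+2e$.
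\end{enumerate}
\end{lem}

These follow from the exact sequence of a closed subset, the Leray spectral
sequence with compact supports, the K\"unneth formula, and integration along
the fibers. The first two hold for any sheaf of coefficients on $Y$. We use the
lemma without further mention.

\begin{lem}\label{artin}
Let $M$ be a smooth variety of dimension $e$. Let $f:M\to M'$ be an affine morphism,
and $g:M'\to M''$ a proper morphism to an affine variety, with fibers of dimension
at most $\delta$. Then $v(M)\geq e-\delta$.
\end{lem}

\begin{proof}
The complex $\Bbbk[e]$ is perverse. By Artin's theorem, direct image with compact
supports along an affine morphism preserves ${}^pD^{\geq0}$, while $Rg_*$ sends
${}^pD^{\geq0}$ to ${}^pD^{\geq-\delta}$ \cite[4.1.2, 4.2.4]{BBD}. Apply this to $f$,
to $g$, and to the map from $M''$ to a point.
\end{proof}

\begin{lem}\label{sym}
Let $K$ be a compact connected polyhedron, $S\subset K$ a nonempty finite set, and
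$U=K-S$. For every local system $\Lambda$ we have
$$H^i_c\Big(\prod_a\Sym^{m_a}U;\Lambda\Big)=0\qquad\text{for } i<\sum_a m_a .$$
\end{lem}

\begin{proof}
Triangulate $K$ with $S$ among the vertices. Choose a spanning forest in which each
tree contains exactly one point of $S$. A vertex outside $S$, together with the open
edge leading from it towards $S$, is a half-open interval. These intervals and
the remaining open simplices of positive dimension stratify $U$.

Counting the points in each stratum $e$, we stratify $\prod\Sym^{m_a}U$ by products
of spaces $\Sym^b e$. These products are contractible, so $\Lambda$ is constant on
them. It remains to see that $\Sym^b e$ has no compactly supported cohomology below
degree $b$, with any constant coefficients. For $b>0$ we have
$$\Sym^b[0,\infty)\cong[0,\infty)^b,\qquad \Sym^b\R\cong\R\times[0,\infty)^{b-1},$$
and $H^*_c([0,\infty))=0$. This settles the strata of dimension one. The fibers of
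$\Sym^b\R^j\to\Sym^b\R^{j-1}$ are products $\prod\Sym^{b_i}\R$ with $\sum b_i=b$,
which settles the others.
\end{proof}

We recall two facts about fundamental groups. By Smale's theorem \cite{Smale}, a
proper semialgebraic map whose fibers are nonempty, connected and simply connected
is bijective on $\pi_0$ and $\pi_1$. For a connected complex $X$ and $d\geq2$
we have $\pi_1\Sym^dX=H_1(X;\Z)$, compatibly with the addition of a base point.

If $Y$ is a space over $\Sym^dX$ and $U\subset X$, we write $Y_U$ for the
preimage of $\Sym^dU$. Local systems on $\Sym^dX$ are pulled back to $Y_U$ without change
of notation.

\begin{lem}\label{criterion}
Let $X$ be a connected quasi-projective scheme. Let $A\subset B$ be a closed inclusion
of connected semialgebraic spaces, proper over $\Sym^dX$, such that both projections
are bijective on $\pi_1$. Suppose that
$$H^i_c((B-A)_K;\Lambda)=0\qquad\text{for }i\leq q,$$
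for all local systems $\Lambda$ on $\Sym^dX$ and all sufficiently large compact
connected polyhedra $K\subset X$. Then $A\hook B$ is $q$-connected.
\end{lem}

\begin{proof}
The displayed group is $H^i(B_K,A_K;\Lambda)$. Exhaust $X$ by such polyhedra. The
Milnor sequence gives $H^i(B,A;\Lambda)=0$ for $i\leq q$. With
$\Lambda=\Hom(\Z[\pi_1],\Q/\Z)$ this says that the pair of universal covers has no
homology up to degree $q$, and the Hurewicz theorem applies.
\end{proof}

\section{Quot schemes and orthogonal labels}

From now on $X$ is a connected quasi-projective scheme whose irreducible components
have dimension at least two, and $E$ is a vector bundle of rank $r\geq1$ on $X$.

\begin{defi}
We denote by $Q^d(E)$ the Quot scheme of quotients $E\to T$, where $T$ has finite
support and length $d$. The support with multiplicities defines a proper map
$\pi:Q^d(E)\to\Sym^dX$.
\end{defi}

The direct sum of quotients with disjoint supports is a local homeomorphism of Quot
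schemes. In particular the fiber of $\pi$ over $\sum m_ax_a$ is
$\prod Q^{m_a}(E)_{x_a}$. If $(R,\mm)$ is the local ring at $x$, the {\em punctual}
Quot scheme $Q^j(E)_x$ is the projective variety of submodules of colength $j$
in $R^r$. These are the spaces of labels.

The next lemma is the usual source of affine cells in Quot schemes. We refer to it as
{\em cutting along} $M'$.

\begin{lem}\label{cut}
Let $M'\subset M$ be finitely generated $R$-modules. Consider the locally closed set of
submodules $J\subset M$ of colength $j$ such that the image of $M'$ in $M/J$ has
a given length. On this set the map
$$J\longmapsto(J\cap M',\,J+M')$$
is continuous. Its fiber through $J$ is an affine space modelled on
$$\Hom_R\big((J+M')/M',\;M'/(J\cap M')\big).$$
\end{lem}

\begin{proof}
All the submodules $J$ contain $\mm^jM$. Intersection and sum with a fixed subspace
are continuous on any subset of a Grassmannian where their dimensions are constant.
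The fiber over $(J_1,J_2)$ is the set of $R$-linear complements to $M'/J_1$ in $J_2/J_1$.
\end{proof}

\begin{lem}\label{simply}
The punctual Quot schemes are nonempty, connected and simply connected. Hence
$Q^d(E)$ is connected, and $\pi$ is bijective on $\pi_1$.
\end{lem}

\begin{proof}
Consider the projective variety of pairs $J'\subset J\subset R^r$ of colengths $j+1$
and $j$. Its fiber over $J$ is the space of hyperplanes in $J/\mm J$, and its fiber
over $J'$ is the space of lines in the socle of $R^r/J'$. Both are nonempty projective
spaces, since $R$ is not Artinian. By Smale's theorem $Q^j(E)_x$ and $Q^{j+1}(E)_x$
have the same $\pi_0$ and $\pi_1$, and $Q^0(E)_x$ is a point. For the last assertion
apply Smale's theorem to $\pi$.
\end{proof}

Let $\Fl_d(\C^N)$ be the space of $d$-tuples of mutually orthogonal lines in $\C^N$.

\begin{defi}{\rm\cite{Segal77}}
The space $F^N_d(X)$ consists of the families $(V_x)_{x\in X}$ of mutually orthogonal
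subspaces of $\C^N$ of total dimension $d$. It has the quotient topology from
$X^d\times\Fl_d(\C^N)$, where the lines placed at the same point are summed. We
put $F_d(X)=\bigcup_NF_d^N(X)$.
\end{defi}

This is the configuration space with labels in the partial abelian monoid of subspaces
of $\C^\infty$ under orthogonal sum. That partial monoid defines a special
$\Gamma$-space whose spectrum is $ku$, and Segal's theorem takes the following form.

\begin{prop}{\rm\cite{Segal74}, \cite[\S1]{Segal77}}\label{segal}
The space $\coprod_dF_d(X)$ is an $E_\infty$-space under orthogonal sum. Its group
completion is $\Omega^\infty(ku\wedge X_+)$, naturally in $X$.
\end{prop}

Orthogonal projection onto the spaces $V_x$ gives a surjection
$\oo^N\to\bigoplus_xV_x\otimes\C_x$, where $\C_x$ is the residue field at $x$. We extend
it by zero on $E$. The resulting map on $X^d\times\Fl_d(\C^N)$ is continuous,
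semialgebraic and proper. It identifies $F^N_d(X)$ with a closed subspace of
$Q^d(E\oplus\oo^N)$.

\begin{prop}\label{largeN}
For $N\geq d$, the fibers of $Q^d(E\oplus\oo^N)-F^N_d(X)$ over $\Sym^dX$ have
$v>2(N-d)$. The inclusion $F_d^N(X)\hook Q^d(E\oplus\oo^N)$ is $2(N-d)$-connected.
\end{prop}

\begin{proof}
Let $m\leq d$. In $Q^m(E\oplus\oo^N)_x$ the quotients with $\mm T=0$ form a
Grassmannian. On the complement we cut along $\mm R^{r+N}$. The fibers are modelled on
$\Hom_R(V,\mm T)$, where $V$ is killed by $\mm$ and has dimension at least $r+N-m$.
So the complement has $v\geq2(N-d)+2$.

It follows that the cohomology of the fiber of $Q^d(E\oplus\oo^N)$ over $\sum m_ax_a$
agrees up to degree $2(N-d)$ with that of $\prod BU(m_a)$, by means of the
tautological bundles. The fiber of $F^N_d(X)$ is the manifold of orthogonal subspaces
of dimensions $m_a$. It is simply connected and has the same cohomology in this range.
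This proves the first assertion. The second follows from Smale's theorem and
Lemma \ref{criterion}.
\end{proof}

For a sequence ${\bf m}=(m_0,m_1,\dots)$ of natural numbers with sum $d$, let
$$\sigma_{\bf m}:\prod_a\Sym^{m_a}X\longrightarrow\Sym^dX$$
be the sum map, and put $\deg{\bf m}=2\sum_a a\,m_a$.

\begin{lem}\label{sheaves}
For $\pi:F^N_d(X)\to\Sym^dX$ and $b\leq2(N-d)$ there is an isomorphism
$$R^b\pi_*\Z\cong\bigoplus_{\deg{\bf m}=b}(\sigma_{\bf m})_*\Z .$$
\end{lem}

\begin{proof}
In this range $H^*(\Fl_d(\C^N))=\Z[u_1,\dots,u_d]$. Let $\sigma:X^d\to\Sym^dX$ be
the projection. Pullback to $X^d\times\Fl_d(\C^N)$ maps $R^*\pi_*\Z$ to
$(\sigma_*\Z\otimes\Z[u_1,\dots,u_d])^{\Sigma_d}$. On the stalk at $\sum n_ax_a$ this is
the standard isomorphism of $H^*(\prod BU(n_a))$ with the invariants of
$\prod\Sigma_{n_a}$. Now decompose the polynomial ring into orbits of monomials. A
monomial in which $m_a$ variables have exponent $a$ has stabilizer $\prod\Sigma_{m_a}$,
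and its orbit contributes $(\sigma_{\bf m})_*\Z$.
\end{proof}

The fibers of $\pi$ have free cohomology, so $R^b\pi_*\Lambda=\Lambda\otimes R^b\pi_*\Z$
for a local system $\Lambda$ on $\Sym^dX$.

\begin{cor}\label{open}
Let $K\subset X$ be a compact connected polyhedron, and $U$ the complement in $K$ of a
nonempty finite set. If $N\geq2m$, then $H^i_c(Q^m(E\oplus\oo^N)_U;\Lambda)=0$ for
$i<m$ and every local system $\Lambda$ on $\Sym^mX$.
\end{cor}

\begin{proof}
By Proposition \ref{largeN} we may replace the Quot scheme by $F^N_m(X)$. In the Leray
spectral sequence of $\pi$, the terms of total degree less than $m$ vanish by
Lemmas \ref{sheaves} and \ref{sym}.
\end{proof}

\begin{prop}\label{stable}
For $d\geq1$ the group completion map $F_d(X)\to\Omega^\infty_d(ku\wedge X_+)$ is
$d$-connected.
\end{prop}

\begin{proof}
Fix $x_0\in X$. Placing the last coordinate line at $x_0$ gives an inclusion
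$F^N_d(X)\hook F^{N+1}_{d+1}(X)$. We show that it is $d$-connected for large $N$.
On fundamental groups it is $\pi_1\Sym^dX\to\pi_1\Sym^{d+1}X$. This is surjective for
$d=1$, which suffices, and bijective for $d\geq2$.

Let $d\geq2$, and work over a compact connected polyhedron $K$ containing $x_0$. In
the description of Lemma \ref{sheaves}, restriction sets $x_{d+1}=x_0$ and $u_{d+1}=0$.
It kills the summand ${\bf m}$ if $m_0=0$. Otherwise it maps this summand onto the summand
$(m_0-1,m_1,\dots)$, by restriction along $\Sym^{m_0-1}K\hook\Sym^{m_0}K$. Thus the
relative Leray spectral sequence is made of the groups
$$H^i_c\Big(\Sym^{m_0}(K-x_0)\times\prod_{a>0}\Sym^{m_a}K;\Lambda\Big),$$
in total degree $i+\deg{\bf m}$. They vanish for $i<m_0$, by Lemma \ref{sym} and
projection onto the compact factors. Since $m_0+\deg{\bf m}\geq d+1$,
Lemma \ref{criterion} applies.

Let $F_\infty(X)$ be the telescope of the resulting maps $F_d(X)\to F_{d+1}(X)$. We have
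shown that $F_d(X)\to F_\infty(X)$ is $d$-connected. By Proposition \ref{segal} and the
group completion theorem with local coefficients \cite{MS,RW}, the map from
$F_\infty(X)$ to a component of $\Omega^\infty(ku\wedge X_+)$ is acyclic. Its kernel on
$\pi_1$ is a perfect subgroup of $H_1(X;\Z)$, hence trivial. So it is a weak equivalence.
\end{proof}

Put $Q^d(E\oplus\oo^\infty)=\bigcup_NQ^d(E\oplus\oo^N)$. We define $\alpha_d$, up to
homotopy, by
\begin{equation}\label{alpha}
Q^d(E)\hook Q^d(E\oplus\oo^\infty)\overset{\simeq}{\longleftarrow}F_d(X)
\longrightarrow\Omega^\infty_d(ku\wedge X_+).
\end{equation}
The middle arrow is a weak equivalence by Proposition \ref{largeN}. The rest of the
paper concerns the first arrow.

\section{The punctual case}

Fix $N\geq1$. The closed subspace $Q^m(E)\subset Q^m(E\oplus\oo^N)$ consists of
the quotients that vanish on $\oo^N$.

\begin{defi}
We put $W^m=Q^m(E\oplus\oo^N)-Q^m(E)$. A point $x\in X$ is {\em bad} for a quotient
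$T$ if the map $\oo^N\to T_x$ is nonzero. The {\em type} of an element of $W^m$ is the
unordered list $(j_1,\dots,j_s)$, $s\geq1$, of the lengths of $T$ at its bad points.
\end{defi}

\begin{lem}\label{types}
Let $U\subset X$ be locally closed. The types stratify $W^m_U$. On the stratum of type
$(j_1,\dots,j_s)$ the bad points, labelled by their lengths, vary continuously. The
fiber over $(x_1,\dots,x_s)$ is
$$\prod_{a=1}^sW^{j_a}_{x_a}\times Q^{m'}(E)_{U-\{x_1,\dots,x_s\}},
\qquad m'=m-\sum_a j_a .$$
\end{lem}

\begin{proof}
Choose disjoint small neighbourhoods of the points in the support of $T$. A nearby
quotient splits into parts supported in these neighbourhoods. It is an open condition
that $\oo^N$ maps nontrivially to a given part. So a nearby quotient has a bad point
near each bad point of $T$, and the sets $\{s\leq\text{const}\}$ are closed. Where $s$ is
constant, the bad points vary continuously and their lengths are upper semicontinuous.
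We order the strata first by increasing $s$ and then by decreasing $\sum j_a$. The
description of the fiber comes from splitting off the stalks at the bad points.
\end{proof}

We now estimate $v(W^j_x)$. Let $(R,\mm)$ be the local ring at $x$, and $\nn$ its
nilradical. We need some constants that do not depend on $x$. Huneke's uniform
Brian\c{c}on--Skoda theorem \cite[Theorem 4.13]{Huneke} states that in a reduced
$\C$-algebra of finite type there is an integer $\kappa$ such that
$\overline{I^a}\subset I^{a-\kappa}$ for all ideals $I$ and all $a\geq\kappa$. The bar
denotes integral closure. Using a finite affine cover of $X$, we choose $\kappa$ so
that at every point:
\begin{enumerate}
\item $\nn^\kappa=0$, and $\mm$ and all powers of $\nn$ can be generated by $\kappa$ elements;
\item $\overline{\mm^a}\subset\mm^{a-\kappa}+\nn$ for $a\geq\kappa$.
\end{enumerate}

Let $\nu_1,\dots,\nu_h$ be the Rees valuations of $\mm$, scaled so that $\nu_i(\mm)=1$.
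They are the orders of vanishing along the exceptional prime divisors of the normalized
blow-up of $X_{\rm red}$ at $x$. An element $g$ lies in $\overline{\mm^a}$ exactly
when $\nu_i(g)\geq a$ for all $i$ \cite[Chapter 10]{HS}. At a smooth point there is only
one of them, the order of vanishing.

Each of these divisors has positive dimension, by our hypothesis on $X$, and maps
finitely to the projectivized tangent space. Hence for each $i$ there are $u,w\in\mm$
of value $1$ whose ratio is not constant on the divisor. It follows that
\begin{equation}\label{two}
\nu_i(P(u,w))=p\quad\text{for every nonzero complex binary form $P$ of degree $p$.}
\end{equation}
This is the only place where dimension at least two is needed. We extend $\nu_i$ to
$R^r$ by taking the minimum over the coordinates.

\begin{lem}\label{hom}
For each $q\geq1$ there is a constant $c$, depending only on $q$ and $\kappa$, with the
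following property. If $V$ is a finitely generated $R$-module with
$\Ann V\subset\mm^{q^2+1}+\nn$, and $T$ is a module of finite length greater than $c$,
then $\dim\Hom_R(V,T)\geq q$.
\end{lem}

\begin{proof}
Suppose that $T\neq0$ and $\dim\Hom_R(V,T)<q$. We bound the length of $T$. Note that
$V\neq0$, and that $\mm^q$ kills $\Hom_R(V,T)$. Every linear map from $V/\mm V$ to the
socle of $T$ is a homomorphism. So $V$ has $g<q$ generators, and the socle has
dimension less than $q$.

We use the argument of McCoy's theorem on linear systems. Present $V$ by a matrix
$(\varphi_{ik})$ with $g$ rows, so that
$$\Hom_R(V,T)=\Big\{(t_i)\in T^g\;:\;\sum_i\varphi_{ik}t_i=0\text{ for all }k\Big\}.$$
Let $I_s$ be the ideal of its $s\times s$ minors. Then $I_0=R$ and $I_g\subset\Ann V$.
Write $T[I]$ for the submodule killed by an ideal $I$. Let $s<g$ and $\tau\in T[I_{s+1}]$.
For any choice of $s+1$ rows and $s$ columns, multiply $\tau$ by the signed maximal minors
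of that submatrix, and put zero in the other rows. By Laplace expansion this vector
solves the system, so it is killed by $\mm^q$. Therefore
$\mm^qT[I_{s+1}]\subset T[I_s]$, and by iteration $\mm^{q^2}T[\Ann V]=0$.

Thus every element of $T[\nn]$ killed by $\mm^{q^2+1}$ is killed by $\mm^{q^2}$. It
follows that $\mm^{q^2}T[\nn]=0$. The bound on the socle now embeds $T[\nn]$ in $q$
copies of the dual of $R/\mm^{q^2}$, which bounds its length. Finally, multiplication
by the generators of $\nn^i$ embeds $T[\nn^{i+1}]/T[\nn^i]$ in $T[\nn]^\kappa$, and
$T=T[\nn^\kappa]$.
\end{proof}

\begin{prop}\label{local}
We have $v(W^j_x)\geq2$ for all $j\geq1$. Moreover $v(W^j_x)$ tends to infinity with $j$,
uniformly in $x$, $N$ and $\Bbbk$.
\end{prop}

\begin{proof}
A point of $W^j_x$ is a submodule $J\subset R^r\oplus R^N$, with quotient $T$ of length
$j$, such that the image $T'$ of $R^N$ in $T$ is nonzero. Let $I\subset R^r$ be the
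projection of $J$. Cutting along $R^N$ gives fibers modelled on $\Hom_R(I,T')$. Their
dimension is at least the number $g(I)\geq1$ of generators of $I$. This proves the
first assertion.

Fix $q$, take $c$ from Lemma \ref{hom}, and put $a=q^2+1+\kappa$. Let $o_i$ be the
minimum of $\nu_i$ on $I$, and put
$$D=\{f\in R^r\;:\;\nu_i(f)\geq o_i+a\text{ for all }i\}.$$
Let $T''$ be the image of $D\oplus R^N$ in $T$. The numbers $o_i$ are upper
semicontinuous. They take finitely many values, because $\mm^jR^r\subset I$. We stratify
$W^j_x$ by their values, which determine $D$, and then by the lengths of $T'$ and $T''$.
We show that each stratum has $v\geq2q$ when $j$ is large.

Suppose first that $T''$ has length greater than $c$. Cut along $D\oplus R^N$. Along a
fiber the submodules $I+D$ and $J\cap(D\oplus R^N)$ are constant. The first determines
the $o_i$, and the second determines $T'$ and $T''$. So the stratum is a union of whole
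fibers. They are modelled on $\Hom_R(V,T'')$, where $V=(I+D)/D$. If $g$ kills $V$,
apply it to an element of $I$ of value $o_i$ to get $\nu_i(g)\geq a$. Hence
$$\Ann V\subset\overline{\mm^a}\subset\mm^{q^2+1}+\nn .$$
By Lemma \ref{hom} the fibers have dimension at least $q$.

Suppose now that $T''$ has length at most $c$. Cut along $R^N$. The stratum is again a
union of whole fibers, because the length of $T''$ is the sum of the lengths of $T'$
and $(I+D)/I$. It suffices to prove $g(I)\geq q$. Choose $i$ with $o_i$ maximal, and
put $p=\lceil o_i\rceil+a+c$. Then
$$\mm^pR^r\subset\mm^cD\subset I .$$
In particular $j\leq c+r\dim R/\mm^p$, so $p$ tends to infinity with $j$, uniformly in $x$.
Place the forms $P(u,w)$ of \eqref{two} in the first coordinate. They give a subspace
of $I$ of dimension $p+1$ whose nonzero elements have value $p$. All elements of
$\mm^{a+c+2}I$ have value greater than $p$. Therefore
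$$p+1\leq\dim I/\mm^{a+c+2}I\leq g(I)\dim R/\mm^{a+c+2}.$$
The last factor is bounded in terms of $q$ and $\kappa$. So $g(I)\geq q$ for large $j$.
\end{proof}

\section{Configurations on a line}

In this section $X=\C^n$ with $n\geq2$, and $E=\oo^r$. The coordinates are
$y=(y_1,\dots,y_{n-1})$ and $z$. We identify $\C$ with the $z$-axis. For $U\subset\C$ we
abbreviate $Q^m(\oo^r)_U$ to $Q^m_r(U)$. Its elements are supported on the axis as
sets, but may be thick in the directions $y$.

The compactly supported cohomology of $Q^m_r(\C)$ plays the role of the $E_2$-homology
of the space of labels. We follow the principle of Galatius, Kupers and Randal-Williams
\cite{GKRW} that a vanishing line for $E_2$-homology gives a stable range, although we
shall not need their theory. The vanishing line is obtained by forgetting the
action of $z$. The fibers of this operation are smooth, whatever the singularities of
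the Quot scheme.

\begin{prop}\label{line}
Let $U\subset\C$ be the complement of a finite set. Then:
\begin{enumerate}
\item $v(Q^m_r(U))\geq m$;
\item $v(Q^m_r(\C^*))\geq m+1$ and $v(Q^m_r(\C))\geq m+2$ if $m\geq2$;
\item $v(Q^m_r(\C))\geq m+3$ if $m\geq3$ and $r\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $m\geq1$. Restriction of scalars makes a point of $Q^m_r(U)$ into a
$\C[y]$-module of dimension $m$, on which the $y_i$ are nilpotent. Such modules are the
$GL_m$-orbits in the variety of commuting nilpotent matrices. By Rosenlicht's theorem
\cite{Rosenlicht} this variety has an invariant stratification whose pieces have
geometric quotients. So $Q^m_r(U)$ has a stratification whose pieces map to varieties,
with fibers
$$M_T=\{\text{quotients isomorphic to $T$ as $\C[y]$-modules}\}.$$
It is enough to bound $v(M_T)$ whenever $M_T$ is nonempty.

Let $A=\End_{\C[y]}(T)$. Then $M_T=P/A^\times$. Here $P\subset A\times T^r$ is the open
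set of pairs $(Z,e)$ such that $Z$ has its eigenvalues in $U$, and $e_1,\dots,e_r$
generate $T$ under $y$ and $Z$. The map $P\to M_T$ is a principal bundle, being a
reduction of the frame bundle of the tautological bundle.

Put $\bar T=T/(y)T$ and $t=\dim\bar T$. Let $\bar A\subset\End_\C(\bar T)$ be the image of
$A$, and let $A_0$ be the kernel, a nilpotent ideal. The operator $Z$ has the same set of
eigenvalues on $T$ and on $\bar T$. Together with Nakayama's lemma, this shows that $P$ is
the full preimage of the analogous open set $\bar P\subset\bar A\times\bar T^r$. Put
$H=\bar A^\times$ and $\bar M=\bar P/H$.

Let $P'\subset\End_\C(\bar T)\times\bar T^r$ be defined by the same conditions as $\bar P$.
It is a principal $GL(\bar T)$-bundle over the Quot scheme of length $t$ quotients of
$\oo_U^r$ on the curve $U$. Hence $\bar M$ is a smooth closed subvariety of $P'/H$, of
dimension $rt$. The map $M_T\to\bar M$ is a holomorphic submersion. A fiber is the base of a
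principal bundle with group $1+A_0$, whose total space is an affine space modelled on
$A_0\times((y)T)^r$. So the fiber is contractible of dimension $r(m-t)$, and
\begin{equation}\label{reduce}
v(M_T)=2r(m-t)+v(\bar M).
\end{equation}

We claim that $v(\bar M)\geq t$. Filter $\bar T$ by the powers of the Jacobson radical of
$\bar A$, and let $G\subset GL(\bar T)$ be the stabilizer of this flag. Then $H\subset G$,
and the unipotent radical $H_u$ lies in the unipotent radical $G_u$. The variety $G/H_u$
is a bundle over the affine variety $G/G_u$, with fiber the affine space $G_u/H_u$. So it
is affine, and so is its quotient $G/H$ by the reductive group $H/H_u$. Thus
$P'/H\to P'/G$ is an affine morphism.

It restricts to an affine morphism $\bar M\to M'$, where $M'$ parametrizes the length $t$
quotients of $\oo_U^r$ together with a flag of subsheaves of the given lengths. The
support map $M'\to\Sym^tU$ is proper. Its fibers have dimension at most $(r-1)t$, because
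$M'$ is the image of the variety of quotients with a complete flag, which is an iterated
$\mathbb P^{r-1}$-bundle over $U^t$. Since $\Sym^tU$ is affine, Lemma \ref{artin} proves
the claim.

If $U=\C$, then adding scalars to $Z$ splits $\bar M$ as the product of $\C$ and the
subvariety where $Z$ has trace zero on $\bar T$. Lemma \ref{artin} gives $v\geq t-1$ for
this subvariety, so $v(\bar M)\geq t+1$. By \eqref{reduce} we have in all cases
$$v(M_T)\geq m+(2r-1)(m-t),$$
and we gain one more if $U=\C$. This proves (1). It also gives the bounds in (2) and (3)
when $t<m$.

If $t=m$, then $y$ acts by zero and $M_T$ is the Quot scheme of $\oo_U^r$ on the curve.
Filter a quotient by the images of $\oo\subset\oo^2\subset\dots\subset\oo^r$, and stratify by
the lengths $m_1,\dots,m_r$ of the successive quotients. As in Lemma \ref{cut}, a stratum
is an iterated vector bundle over $\prod\Sym^{m_i}U$, of total rank $\sum_{k<i}m_k$. If $s$
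of the $m_i$ are nonzero, this rank is at least $s-1$. For $b>0$ we have
$\Sym^b\C\cong\C^b$ and $\Sym^b\C^*\cong\C^{b-1}\times\C^*$. Hence $v(M_T)\geq2m$ for
$U=\C$. For $U=\C^*$ each stratum has $v\geq2m-s+2(s-1)\geq2m-1$. These bounds imply (2)
and (3).
\end{proof}

\begin{thm}\label{sharp}
At a smooth point $x$ of any $X$ as in Section 2, we have $v(W^j_x)\geq j+1$ for all
$j\geq1$.
\end{thm}

\begin{proof}
The punctual Quot schemes depend only on the completed local ring, so we may take the
origin of $\C^n$. Fix $N$ and $\Bbbk$, and write $v_j=v(W^j_0)$. Suppose that $v_j\leq j$ for
some $j$, and let $i$ be the least value of $v_j$ among these $j$. Then
\begin{equation}\label{minimal}
v_k\geq\min(k+1,i)\qquad\text{for all }k\geq1 .
\end{equation}
By Proposition \ref{local} we have $i\geq2$, and there is a largest $j$ with $v_j=i$. For
this $j$ we have $j\geq i$ and $v_{j+1}\geq i+1$. Put $m=j+1$, so that $m\geq i+1\geq3$.

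Consider the space $W^m_\C=Q^m_{r+N}(\C)-Q^m_r(\C)$. By Proposition \ref{line} and the
exact sequence of the pair,
\begin{equation}\label{total}
v(W^m_\C)\geq m+3\geq i+4 .
\end{equation}
We stratify it as in Lemma \ref{types}. Let $A_0$ and $A_1$ be the strata of types $(j+1)$
and $(j)$, and let $B$ be the union of the others. Both $A_0$ and $A=A_0\cup A_1$ are closed.
Translating the bad point to the origin gives
$$A_0\cong\C\times W^{j+1}_0,\qquad A_1\cong\C\times W^j_0\times\C^*\times\mathbb P^{r-1}.$$
So $H_c^{i+2}(A_0)=0$ and $H^{i+3}_c(A_1)\neq0$. It follows that $H^{i+3}_c(A)\neq0$.

Next we show that $v(B)\geq i+5$. A stratum of type $(k)$ with $k<j$ is
$\C\times W^k_0\times Q_r^{m-k}(\C^*)$, where $m-k\geq2$. By \eqref{minimal} and
Proposition \ref{line} it has
$$v\geq2+\min(k+1,i)+(m-k+1)\geq\min(m+4,\,i+5)=i+5 .$$
On a stratum of type $(j_1,\dots,j_s)$ with $s\geq2$, we use the translations and positive
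dilatations of $z$ to normalize the barycenter and the diameter of the set of bad points.
This splits off a factor $\R^3$. So the stratum has
$$v\geq3+\sum_av_{j_a}+\Big(m-\sum_aj_a\Big).$$
If some $v_{j_a}\geq i$, this is at least $i+5$, because every $v_k$ is at least $2$.
Otherwise $v_{j_a}\geq j_a+1$ for all $a$ by \eqref{minimal}, and it is at least $m+5$.

In the exact sequence
$$H^{i+3}_c(W^m_\C)\longrightarrow H_c^{i+3}(A)\longrightarrow H_c^{i+4}(B)$$
the right term is therefore zero, and the left term is zero by \eqref{total}. The middle
term is not, which is a contradiction.
\end{proof}

\section{Approximation theorems}

We return to a general $X$. The following is a relative local-to-global principle, in the
spirit of the one proved by Kupers and Miller \cite{KM} for open manifolds. Here $X$ may
be compact or singular.

\begin{prop}\label{global}
Let $f$ be a subadditive function from the natural numbers to themselves, with
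$f(m)\leq m$. Suppose that $v(W^j_x)\geq f(j)+1$ for all $j\geq1$ and all $x$, $N$ and $\Bbbk$.
Then $\alpha_d$ is $f(d)$-connected for every $d\geq1$.
\end{prop}

\begin{proof}
Let $K\subset X$ be a compact connected polyhedron. We prove two statements by induction
on $m$, for all finite sets $S\subset K$ and all local systems $\Lambda$ on $\Sym^mX$:
\begin{enumerate}
\item[$(a_m)$] $H^i_c(W^m_{K-S};\Lambda)=0$ for $i\leq f(m)$ and all $N$;
\item[$(b_m)$] $H^i_c(Q^m(E)_{K-S};\Lambda)=0$ for $i<f(m)$, if $S$ is nonempty.
\end{enumerate}
Both are clear for $m=0$. For $(a_m)$ it suffices to consider a fiber
$$\prod_{a=1}^sW^{j_a}_{x_a}\times Q^{m'}(E)_{K-S'},\qquad S'=S\cup\{x_1,\dots,x_s\},$$
of Lemma \ref{types}. Here $m'<m$, and $S'$ is nonempty even if $S$ is empty. On this fiber
$\Lambda$ is pulled back from $\Sym^{m'}X$. By $(b_{m'})$ and the K\"unneth formula, the
compactly supported cohomology vanishes below degree
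$$\sum_a(f(j_a)+1)+f(m')\geq f(m)+1 .$$
For $(b_m)$ take $N\geq2m$ and $i<f(m)$. In the exact sequence
$$H^i_c(Q^m(E\oplus\oo^N)_{K-S};\Lambda)\to H^i_c(Q^m(E)_{K-S};\Lambda)\to
H^{i+1}_c(W^m_{K-S};\Lambda)$$
the left term vanishes by Corollary \ref{open}, and the right term by $(a_m)$.

Now use $(a_d)$ with $S$ empty. By Lemmas \ref{simply} and \ref{criterion}, the inclusion
$Q^d(E)\hook Q^d(E\oplus\oo^N)$ is $f(d)$-connected for all $N$. So the first arrow of
\eqref{alpha} is $f(d)$-connected. The last arrow is $d$-connected by
Proposition \ref{stable}.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a connected quasi-projective complex scheme whose irreducible components have
dimension at least two, and let $E$ be a vector bundle of positive rank. Then the
connectivity of $\alpha_d:Q^d(E)\to\Omega^\infty_d(ku\wedge X_+)$ tends to infinity with $d$.
In particular $\pi_i\Hilb^d(X)\cong ku_i(X)$ for $i>0$ and $d$ large.
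\end{thm}

\begin{proof}
Let $w(j)$ be the minimum of $j$ and of the numbers $v(W^j_x)-1$, over all $x$, $N$ and
$\Bbbk$. By Proposition \ref{local}, $w(j)$ is at least $1$ and tends to infinity. Let $f(m)$
be the minimum of $\sum_aw(j_a)$ over the partitions $m=\sum_aj_a$. Then $f$ satisfies the
hypotheses of Proposition \ref{global}. It tends to infinity, because a bound on
$\sum w(j_a)$ bounds both the number and the size of the parts.
\end{proof}

\begin{thm}\label{smooth}
If moreover $X$ is smooth, then $\alpha_d$ is $d$-connected. In particular
$\pi_i\Hilb^d(X)\cong ku_i(X)$ for $0<i<d$.
\end{thm}

\begin{proof}
By Theorem \ref{sharp} we can take $f(m)=m$ in Proposition \ref{global}.
\end{proof}

The hypothesis on the dimension cannot be dropped, since $\Hilb^d(\C)$ is contractible
while $ku_2(\C)=\Z$. The range is also optimal.

\begin{ex}
Let $d\geq1$ and $n\geq2$, and let $X$ be the product of $\C^{n-1}$ and the complement of
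$d+1$ points in $\C$. Then $\alpha_d$ is not $(d+1)$-connected.
\end{ex}

Indeed $X$ is equivalent to a wedge of $d+1$ circles, so the target of $\alpha_d$ is
equivalent to $BU\times U^{d+1}$. There the product of a basis of $H^1$ is nonzero. On
$Q^d(E)$ all classes of degree one come from $\Sym^dX$, by Lemma \ref{simply}. That space is
equivalent to a complex of dimension $d$. So $\alpha_d$ is not injective on $H^{d+1}$.

Let $BU\langle2n\rangle$ be the $(2n-1)$-connected cover of $BU$, and let $\Map_c$ denote
the space of compactly supported maps.

\begin{cor}
If $X$ is smooth and connected of dimension $n\geq2$, then there is a $d$-connected map from
$\Hilb^d(X)$ to a component of $\Map_c(X,BU\langle2n\rangle)$.
\end{cor}

\begin{proof}
A complex manifold is oriented for $ku$. Poincar\'e duality identifies
$\Omega^\infty(ku\wedge X_+)$ with $\Map_c(X,\Omega^\infty\Sigma^{2n}ku)$, and Bott periodicity
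identifies $\Omega^\infty\Sigma^{2n}ku$ with $BU\langle2n\rangle$.
\end{proof}

Thus $BU\langle2n\rangle$ takes the place of the classifying space of the labels in the
approximation theorem of \cite{Salvatore}.

\begin{cor}
For every $n\geq2$, the ring $H^*(\Hilb^d(\C^n);\Z)$ agrees in degrees less than $d$ with the
polynomial ring on the Chern classes of the tautological bundle.
\end{cor}

\begin{proof}
Projection to a point identifies the target of $\alpha_d$ with $BU$. On $F_d(\C^n)$ the
resulting map classifies $\bigoplus V_x$. This is the restriction of the tautological
bundle $H^0(T)$ on $Q^d(\oo\oplus\oo^\infty)$. So $\alpha_d$ classifies the tautological bundle,
and Theorem \ref{smooth} applies.
\end{proof}

\begin{cor}
Let $X$ be as in Theorem \ref{main}, with Betti numbers $b_i$. For large $d$, the $k$-th Betti
number of $Q^d(E)$ is the coefficient of $t^k$ in
$$\prod_{\substack{i,a\geq0\\(i,a)\neq(0,0)}}\big(1-(-1)^it^{i+2a}\big)^{(-1)^{i+1}b_i}.$$
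If $X$ is smooth, this holds as soon as $d>k$.
\end{cor}

\begin{proof}
The rational cohomology of a connected infinite loop space of finite type is the free graded
commutative algebra on the dual of its rational homotopy. Here the latter is the part of
positive degree in $H_*(X;\Q)\otimes\pi_*ku$.
\end{proof}

For the Hilbert scheme of a smooth projective surface this is the limit of G\"ottsche's
formula \cite{Gottsche}. We also obtain a Lefschetz hyperplane theorem.

\begin{cor}
Let $Y$ be a smooth ample divisor in a smooth connected projective variety $X$ of dimension
$n\geq3$. Then $\pi_i\Hilb^d(Y)\to\pi_i\Hilb^d(X)$ is bijective for $i<\min(d,n-1)$.
\end{cor}

\begin{proof}
The diagram \eqref{alpha} is natural for closed embeddings. The inclusion $Y\subset X$ is
$(n-1)$-connected, so $ku_i(Y)\cong ku_i(X)$ for $i<n-1$. Apply Theorem \ref{smooth} to $X$
and $Y$.
\end{proof}

For singular $X$ we have not obtained a linear range, because Proposition \ref{line} needs a
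coordinate that satisfies no relation. By Proposition \ref{global} it would be enough to find a
linear bound for the punctual Quot schemes. We do not know whether $v(W^j_x)\geq j+1$ holds at
singular points as well.

\end{document}
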